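# Regularity for $Q$-harmonic maps on contact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Hélein's theorem in contact geometry. Every critical point of the conformally invariant energy $\int|\nabla u|^Q$, among maps from a contact sub-Riemannian manifold of Hausdorff dimension $Q$ into an arbitrary closed Riemannian manifold, is locally Hölder continuous. No symmetry of the target and no stationarity of the map is assumed. The same holds on groups of Heisenberg type. In the commutative case the argument covers $n$-harmonic maps, and $H$-systems with bounded $H$ and unrestricted distortion. The proof compares the flux of a solution through a ball with a superlinear power of its energy. A ball on which this ratio is almost maximal must contain a long neck, and a conservation law on necks contradicts maximality.

## 1 Introduction

Let $M$ be a contact manifold of dimension $2n+1$, with a smooth volume and a Hölder continuous metric on the contact distribution. Its Hausdorff dimension is $Q=2n+2$. Let $\mathcal N\subseteq\mathbb R^N$ be a smooth closed submanifold. A map $u:M\to\mathcal N$ with horizontal gradient $\nabla u\in L^Q_{\rm loc}$ is *weakly $Q$-harmonic* if
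$$\operatorname{div}\big(|\nabla u|^{Q-2}\nabla u\big)\perp T_u\mathcal N$$
in the weak sense. This is the Euler–Lagrange system of $\int|\nabla u|^Q$, which is conformally invariant when the volume is induced by the metric. The system is critical: its nonlinear term is merely integrable.

On surfaces, Hélein [Hel91] proved that weakly harmonic maps into any closed manifold are continuous. Rivière [Riv07] derived this, and the corresponding result for $H$-systems, from an antisymmetric structure of the equations.

For Euclidean domains of dimension $n\ge3$, continuity is known for spheres [Str94] and for homogeneous targets [TW95]. General targets and $H$-systems are posed as open problems in [SS17]. Martino and Schikorra [MaSc24] treated them under a Lorentz space condition on the gradient. Antisymmetry alone is not enough in these dimensions [MaSc26, Sch26]. Small-energy estimates for solutions already known to be regular are proved in [MMS26, DL26]. Kolasiński [Kol26], whose paper is our starting point, proved continuity for $H$-systems with bounded continuous $H$ and bounded distortion. He studies the momentum $|Du|^{n-2}Du$ through its push-forward to the target.

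In the subelliptic setting, Hajłasz and Strzelecki [HS98] proved continuity at the critical exponent for maps into round spheres. Their proof uses the conservation laws of the sphere. For the quadratic energy, Jost and Xu [JX98] treated maps with small range, and Wang [Wan03] proved an $\varepsilon$-regularity theorem on Carnot groups. Scalar $Q$-harmonic functions on contact manifolds are treated in [CCLO19]. We know of no result at the critical exponent for general targets, even on the first Heisenberg group.

Two obstacles are specific to the contact case. First, a truncated dilation field does not preserve the contact distribution. The Pohozaev identity therefore involves the vertical derivative of $u$, which the energy does not control. Second, the model singularity is a geodesic composed with the Green function $t$ of the $Q$-Laplacian, and on the Heisenberg group $\nabla t$ vanishes along the vertical axis. The linearised system thus degenerates at every scale, and for a general metric there is no formula for $t$.

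We proceed as follows. The *flux* of $u$ through a ball is bounded by a regular term plus $K$ times a superlinear power of the energy; see 4.2. We show that the best constant $K$ is zero. Otherwise the energy of an almost extremal ball concentrates at a point, by 6.1, and this point is surrounded by a long annulus carrying a small fraction of the energy. Along the annulus the modulus of the flux is almost conserved, with an error independent of the number of scales; see 5.2. At the inner end the energy is no longer concentrated, which is a contradiction. The conservation law uses no inner variations. It rests on a weighted Poincaré inequality for $t$, proved in 3.2.

**Theorem** (cf. 6.3). *Let $\mathcal N$ be any closed Riemannian manifold. Every weakly $Q$-harmonic map into $\mathcal N$, defined on a contact sub-Riemannian manifold or on an open subset of a group of Heisenberg type, is locally Hölder continuous. Its horizontal gradient is locally integrable to a power greater than $Q$.*

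This includes all strictly pseudoconvex CR manifolds. The underlying $\varepsilon$-regularity theorem 6.2 also applies to $\mathbb R^n$. There it covers $n$-harmonic maps and removes the distortion hypothesis from [Kol26].

Several tools are borrowed. Lipschitz truncation is used as in [Lew93, DHM00]. Comparison with spherical means goes back to [SU81], and appears together with fluxes in [DL26] for smooth maps into homogeneous targets. The use of superlinearity to force concentration is that of Lions [Lio85]. The construction in 4.2 is a discrete parallel transport across scales, related to the caloric gauge of [Tao04]. The push-forward in 4.3 is that of [Kol26].

## 2 Notation and the system

**2.1.** In this section we fix notation and describe the systems to which the argument applies. Throughout, $G$ is a Carnot group of homogeneous dimension $Q\ge3$, with neutral element $0$ and dilations $x\mapsto r\cdot x$. The columns of $\nabla u$ are the derivatives $X_iu$ along a left-invariant basis of the first layer, and $W^{1,Q}$ is the horizontal Sobolev space. The symbol $\bullet$ denotes the Euclidean product of vectors or matrices.

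Balls and Lipschitz constants refer to the Carnot–Carathéodory distance $d$. We put $\|x\|=d(0,x)$ and normalise the Haar measure by $|B(x,r)|=r^Q$. We use the Poincaré inequality on balls and the Hardy–Littlewood theorem for the uncentred maximal operator $\mathcal M$; see [HK00]. We set
$$s=Q-\tfrac12,\qquad\kappa=1/Q .$$
Constants $c,C$ depend only on $G$, $N$, and the numbers $\alpha,\Gamma$ below.

**2.2.** An open set $E\ne G$ is covered by *Whitney balls* $B_i=B(x_i,r_i)$, with $r_i=\operatorname{dist}(x_i,G\setminus E)/8$, whose doubles have bounded overlap. There is a subordinate partition of unity with Lipschitz constants at most $C/r_i$.

Suppose $h\ge0$, $h\in L^s(G)$, and $E=\{\mathcal M(h^s)>\lambda^s\}$. Then $h\le\lambda$ almost everywhere outside $E$, and
$$\int_{2B_i}h^s\le C\lambda^s|B_i|.\tag{1}$$
By Vitali's lemma there are disjoint balls $B'\subseteq E$ such that the balls $5B'$ cover $E$ and
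$$\lambda^s|B'|\le2\int_{B'\cap\{h>\lambda/2\}}h^s.\tag{2}$$

**2.3 Definition.** A symmetric matrix $\gamma_0$ with $\Gamma^{-1}\le\gamma_0\le\Gamma$ is *$\Gamma$-tame* if there is a locally Lipschitz function $t$ on $G\setminus\{0\}$ with the following properties. Write
$$|\nabla t|_0^2=\nabla t\,\gamma_0\bullet\nabla t,\qquad J=|\nabla t|_0^{Q-2}\nabla t\,\gamma_0,\qquad\omega=|\nabla t|_0^Q,\qquad c_0=\int_{\{0<t<1\}}\omega .$$

(a) $t(r\cdot x)=t(x)+\log r$, $\ |t(x)-\log\|x\||\le\Gamma$, $\ \|x\||\nabla t(x)|\le\Gamma$, and $c_0\ge\Gamma^{-1}$.

(b) $\operatorname{div}J=0$ in $G\setminus\{0\}$.

(c) For every Lipschitz function $v$,
$$\inf_{v_0\in\mathbb R}\int_{\{0<t<1\}}\omega\,|v-v_0|^2\le\Gamma\int_{\{|t|<\Gamma\}}|\nabla t|^{Q-2}|\nabla v|^2 .$$

By homogeneity, $t$ pushes $\omega\,dx$ forward to $c_0$ times the Lebesgue measure. It pushes $d\nu=\|x\|^{-Q}dx$ forward to a bounded multiple of the Lebesgue measure.

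**2.4.** Let $\Omega$ be an open subset of a ball of radius $2$, and $0<\alpha\le1$. Suppose that $\gamma(x)$ is $\Gamma$-tame for each $x\in\Omega$, and $|\gamma(x)-\gamma(y)|\le\Gamma d(x,y)^\alpha$. For a matrix $P$ with columns $P_i\in\mathbb R^N$ let $|P|_x^2=P\gamma(x)\bullet P$ and
$$\mathcal A(x,P)=|P|_x^{Q-2}P\gamma(x),\qquad\mathcal B(x,y,P)=|P|_x^{Q-2}\sum_{i,j}\gamma^{ij}(x)\,\mathrm{II}_y(P_i,P_j).$$
Here $\mathrm{II}_y$, for $y\in\mathbb R^N$, is a bilinear map $\mathbb R^N\times\mathbb R^N\to\mathbb R^N$, bounded by $\Gamma$ and $\Gamma$-Lipschitz in $y$.

We consider $u\in W^{1,Q}(\Omega,\mathbb R^N)$ and $f\in L^1(\Omega,\mathbb R^N)$ with
$$\int\mathcal A(x,\nabla u)\bullet\nabla\varphi=\int f\bullet\varphi\tag{1}$$
for all bounded $\varphi\in W^{1,Q}$ with compact support in $\Omega$. For a ball $B$ of radius $r$ we set
$$\mu(B)=\int_B|\nabla u|^Q,\qquad a(B)=\Big(r^{s-Q}\int_B|\nabla u|^s\Big)^{1/s}\le\mu(B)^{1/Q},$$
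and we define the *flux*
$$F(B)=\sup\Big\{\int f\bullet\eta:\ \eta=0\text{ outside }B,\ |\eta|\le1,\ \operatorname{Lip}\eta\le1/r\Big\}.$$
These quantities are invariant under translations and dilations. The Whitney partition of unity of an open set $E$ gives
$$\Big|\int_Ef\bullet\varphi\Big|\le C\sum_i\sup_{B_i}\big(|\varphi|+r_i|\nabla\varphi|\big)F(B_i)\tag{2}$$
for Lipschitz $\varphi$, where the sum is over the balls meeting the support of $\varphi$.

**2.5 Definition.** A solution of 2.4(1) is *admissible* if the following conditions hold.

(a) $f\bullet X_iu=0$ almost everywhere, for each $i$.

(b) Almost everywhere, $|f-\mathcal B(x,u,\nabla u)|\le\Gamma|\nabla u|^{Q-1}|\nabla u-W|$ for every matrix $W$ of rank at most one.

(c) $F(B)\le\Gamma\big(a(2B)^Q+\mu(2B)^{1+\kappa}\big)$ whenever $2B\subseteq\Omega$.

In particular $|f|\le C|\nabla u|^Q$. Admissibility is preserved if we restrict $u$ to a ball and rescale that ball to $B(0,2)$.

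## 3 Green functions

**3.1.** In this section we find tame matrices. We use exponential coordinates $(z,\tau)$, where $z$ lies in the first layer, and the gauge $\varrho=(|z|^4+16|\tau|^2)^{1/4}$. On groups of Heisenberg type, $\log\varrho$ is $Q$-harmonic away from $0$ and $|\nabla\log\varrho|=|z|/\varrho^2$; see [HH97]. The same is true on $\mathbb R^n$, where $\tau$ is absent.

For general metrics on the Heisenberg group $\mathbb H^n$ we need three known facts about weak solutions of 2.3(b).

* There is a continuous solution on $G\setminus\{0\}$ with $t(r\cdot x)=t(x)+\log r$ [BHT02].
* Positive solutions satisfy Harnack's inequality [CDG93].
* A solution on $2B$ satisfies $\sup_B|\nabla t|^Q\le C|B|^{-1}\int_{2B}|\nabla t|^Q$. This is Zhong's theorem; see [MZ21, Theorem 1.1].

The constants in the last two facts depend only on $n$ and the ellipticity of $\gamma_0$.

**3.2 Lemma.** *On $\mathbb H^n$ and on $\mathbb R^n$, every positive definite matrix is $\Gamma$-tame, with $\Gamma$ depending only on $n$ and on its extreme eigenvalues. On a group of Heisenberg type the identity matrix is $\Gamma$-tame for some $\Gamma$.*

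*Proof.* We first find $t$ satisfying 2.3(a), 2.3(b), and
$$|\nabla t|\ge|z|/\varrho^2.\tag{1}$$
For the identity matrix we take $t=\log\varrho$. On $\mathbb R^n$ a linear change of variables leads to this case.

Let $G=\mathbb H^n$, $z=(x,y)$, $X_i=\partial_{x_i}-\frac12y_i\partial_\tau$ and $Y_i=\partial_{y_i}+\frac12x_i\partial_\tau$. By Williamson's normal form, a symplectic change of $z$ makes $\gamma_0$ invariant under the rotations $z\mapsto e^{i\theta}z$. This change is an automorphism of $G$ whose bi-Lipschitz constant is controlled by the ellipticity, so we may perform it.

Let $t$ be the solution from 3.1. The difference of two such solutions descends to the compact quotient of $G\setminus\{0\}$ by a dilation. Testing with it there shows that it is constant. Since the rotations fix the vertical axis, they leave $t$ invariant.

Normalise $\max_{\{\varrho=1\}}t=0$. Harnack's inequality for $1-t$ bounds $t$ on the connected set $\{\varrho=1\}$. Caccioppoli's inequality and Zhong's theorem then bound $\|x\||\nabla t|$.

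Let $Z$ and $R$ generate the dilations and the rotations, so that $Zt=1$ and $Rt=0$ in the sense of distributions. The field
$$|z|^2Z+4\tau R=|z|^2\sum_i(x_iX_i+y_iY_i)+4\tau\sum_i(x_iY_i-y_iX_i)$$
is horizontal and has length $|z|\varrho^2$. Applying it to $t$ gives (1), and hence the lower bound for $c_0$.

It remains to derive 2.3(c). Choose $\ell$ with $\{0<t<1\}\subseteq\{1/\ell<\varrho<\ell\}$. Choose a cut-off function $\eta$ of $\varrho$, equal to $1$ on this set and supported in $U=\{1/(2\ell)<\varrho<2\ell\}$. Then $|\nabla\eta|\le C|z|$. Testing 2.3(b) with $t\eta^Q(v-v_0)^2$ and using Young's inequality, we obtain
$$\int\eta^Q\omega\,(v-v_0)^2\le C\int_U|\nabla t|^{Q-2}|\nabla v|^2+C\int_U|z|^Q(v-v_0)^2.\tag{2}$$

For a unit vector $\theta$, the curve $\sigma\mapsto(\sigma\theta,\tau)$ is horizontal, and $|z|$ and $\varrho$ increase along it. For $\sigma<2\ell$,
$$|v(\sigma\theta,\tau)-v_0|^2\le C\int_\sigma^{3\ell}|\nabla v(\sigma'\theta,\tau)|^2\,d\sigma'+C\int_{2\ell}^{3\ell}|v(\sigma'\theta,\tau)-v_0|^2\,d\sigma' .$$
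Multiply by $\sigma^Q$ and integrate over $U$ in polar coordinates for $z$, using $\sigma\le\sigma'$. The last integral in (2) is thus at most
$$C\int_{\{1/(2\ell)<\varrho<4\ell\}}|z|^Q|\nabla v|^2+C\int_O(v-v_0)^2,\qquad O=\{2\ell<|z|<3\ell,\ |\tau|<\ell^2\}.$$
The set $O$ is connected and stays away from $\{z=0\}$. Let $v_0$ be the mean of $v$ over $O$. The Poincaré inequality on chains of balls bounds the second term by the integral of $C|\nabla v|^2$ over a small neighbourhood of $O$. Now (1) gives 2.3(c). ∎

## 4 Flux and truncation

**4.1.** In this section we check admissibility in our examples and show that a bound for the flux controls the level sets of $|\nabla u|$. Both steps use the following truncations.

Fix a ball $B$ of radius $r$ with $2B\subseteq\Omega$, and suppose $b=a(2B)>0$. Let
$$g=\mathcal M(|\nabla u|^s1_{2B})^{1/s},\quad\lambda_j=2^jb/r,\quad E_j=\{g>\lambda_j\},\quad\ell_j=|E_j|^{1/Q},\quad\epsilon_j=2^{-j/4}b^Q .$$
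The maximal theorem gives $|E_j|\le C2^{-js}r^Q$ and $\sum_j\lambda_j^Q|E_j|\le C\mu(2B)$. Since $s/Q\ge3/4$, for $j\ge0$ we have
$$\lambda_j\ell_j\le C\mu(2B)^{1/Q},\qquad(\ell_j/r)\,\lambda_j^Q|E_j|\le C\epsilon_j.\tag{1}$$
Every point is within distance $\ell_j$ of $G\setminus E_j$. Fix $0\le j_0\le C$ with $\ell_j\le r/100$ for $j\ge j_0$.

By the Poincaré inequality, the precise representative of $u$ is $C\lambda_j$-Lipschitz on $\frac32B\setminus E_j$. Let $u_j$ be a $C\lambda_j$-Lipschitz extension of this restriction. On $\frac54B$, for $j\ge j_0$,
$$|u_{j+1}-u_j|\le C\lambda_j\operatorname{dist}(\cdot,G\setminus E_j)\le C\lambda_j\ell_j1_{E_j}.\tag{2}$$

**4.2 Lemma.** *Let $\gamma$ be as in 2.4. Suppose $u$ takes values in $\mathcal N$, and $\int\mathcal A(x,\nabla u)\bullet\nabla\varphi=0$ for all bounded, compactly supported $\varphi\in W^{1,Q}$ with $\varphi\in T_u\mathcal N$ almost everywhere. If $\mu(\Omega)$ is small, then $u$ is admissible with a larger $\Gamma$. The smallness and the new $\Gamma$ depend on $\mathcal N$.*

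*Proof.* For $y$ near $\mathcal N$, let $\Pi(y)$ be the orthogonal projection onto the tangent space at the nearest point of $\mathcal N$. Testing with $\Pi(u)\varphi$ gives 2.4(1) with $f=\mathcal B(x,u,\nabla u)\perp T_u\mathcal N$. Here $\mathrm{II}$ is an extension of the second fundamental form, up to sign. This proves 2.5(a) and 2.5(b).

Let $\eta$ compete in the definition of $F(B)$, and use 4.1. On $\frac54B$ we have $\operatorname{dist}(u_j,\mathcal N)\le C\lambda_j\ell_j$, which is small. Hence $\Pi_j=\Pi(u_j)$ is defined and $|\nabla\Pi_j|\le C\lambda_j$. With $\Pi_j^\perp=I-\Pi_j$, put
$$V_{j_0}=\Pi_{j_0}\eta,\qquad V_{j+1}=\Pi_{j+1}V_j,\qquad R_j=\Pi_j(\nabla V_j-\nabla\eta).$$
Then $|V_j|\le1$ and $|R_{j_0}|\le Cb/r$. Differentiating $\Pi_j^2=\Pi_j$ and $\Pi_jV_j=V_j$ gives $\Pi_j\nabla\Pi_j=(\nabla\Pi_j)\Pi_j^\perp$ and $\Pi_j^\perp\nabla V_j=(\nabla\Pi_j)V_j$. Therefore
$$R_{j+1}=\Pi_{j+1}R_j+(\nabla\Pi_{j+1})\Pi_{j+1}^\perp\Pi_jV_j+\Pi_{j+1}\Pi_j^\perp\big((\nabla\Pi_j)V_j-\nabla\eta\big).$$
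Both $\Pi_{j+1}^\perp\Pi_j$ and $\Pi_{j+1}\Pi_j^\perp$ are bounded by $|\Pi_{j+1}-\Pi_j|$. By 4.1(2),
$$\sup_j|R_j|\le Cb/r+C\sum_{j\ge j_0}\lambda_j\ell_j(\lambda_j+1/r)1_{E_j}.$$

It follows that $|\nabla V_j|\le C(g+1/r)$. The sequence is constant from the index $j$ on outside $E_j$. It therefore converges in $W^{1,Q}$ to a bounded map $V\in T_u\mathcal N$ vanishing outside $B$. Since $f\bullet V=0$, and the columns of $\mathcal A(x,\nabla u)$ are tangent to $\mathcal N$,
$$\int f\bullet\eta=\int\mathcal A(x,\nabla u)\bullet\nabla(\eta-V)\le C\int_B|\nabla u|^{Q-1}\sup_j|R_j| .$$
By 2.2(1), $\int_{B\cap E_j}|\nabla u|^{Q-1}\le C\lambda_j^{Q-1}|E_j|$. Using 4.1(1), we conclude that
$$\int f\bullet\eta\le Cb^Q+C\sum_{j\ge j_0}(\lambda_j\ell_j+\ell_j/r)\lambda_j^Q|E_j|\le Cb^Q+C\mu(2B)^{1+\kappa}.\qquad∎$$

**4.3 Lemma.** *Let $G=\mathbb R^n$, $N=n+1$ and $\gamma=I$. Suppose $f=H(u)\,\mathbf Ju$, where $H$ is a bounded Borel function and $\mathbf Ju$ is the vector product of the partial derivatives. If $\mu(\Omega)\le1$, then $u$ is admissible, with $\Gamma$ depending on $n$ and $\sup|H|$.*

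*Proof.* Condition 2.5(a) is clear. Condition 2.5(b) holds with $\mathrm{II}=0$, because the second singular value of $\nabla u$ is at most $|\nabla u-W|$.

Let $v$ consist of $n$ of the components of $u$. Let $\zeta$ be a cut-off function supported in $2B$ and equal to $1$ on $B$. Let $T$ be the push-forward of $\zeta|\nabla u|^{n-2}\nabla v\nabla v^{\mathsf T}dx$ by $v$. Testing with $\zeta\,\psi(v)$ shows that $\operatorname{div}T$ is a measure of mass at most $C(\mu(2B)+a(2B)^{n-1})$.

By the area formula for Sobolev maps [Haj00], $T\ge T_0\,dy$. Here $T_0(y)$ is the sum of the matrices $|\nabla u|^{n-2}\nabla v\nabla v^{\mathsf T}/|\det\nabla v|$ over the preimages of $y$ in $B$ with $\det\nabla v\ne0$, after a null set has been removed from $B$. Let $k(y)$ be the number of these preimages. Each term has determinant at least $1$, so $\det T_0\ge k^n$.

Serre's inequality [Ser18] states that $\int(\det T)^{1/(n-1)}\le C\|\operatorname{div}T\|_{L^1}^{n/(n-1)}$ for smooth integrable fields of symmetric non-negative matrices on $\mathbb R^n$. We apply it to mollifications of $T$ and use Fatou's lemma:
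$$\int_B|\det\nabla v|=\int k\le\int k^{n/(n-1)}\le C\big(\mu(2B)^{n/(n-1)}+a(2B)^n\big).$$
Summing over the choices of $v$ gives 2.5(c). ∎

**4.4.** Let $K\ge0$, $L\ge1$ and $A>0$. An admissible solution has *type $(K,L,A)$* if $\mu(\Omega)\le A^Q$ and
$$F(B)\le K\mu(2B)^{1+\kappa}+L\,a(2B)^Q\qquad\text{whenever }2B\subseteq\Omega.\tag{1}$$
In 4.5 and 5.2 we assume this, together with $LA\le c$ for a sufficiently small constant $c$. No constant will depend on $K$, $L$ or $A$.

The proof of 4.5 tests the system with differences of truncations. It shows that the energy in a range of levels of $|\nabla u|$ is controlled by the energy at the two ends of the range.

**4.5 Lemma.** *There is $0<\delta\le1/4$ with the following property. If $B$ has radius $r$, $2B\subseteq\Omega$, $b=a(2B)$ and $S=K\mu(2B)^{1+\kappa}$, then*
$$\lambda^{Q-s}\int_{B\cap\{|\nabla u|>\lambda\}}|\nabla u|^s\le C\Big(\big(\tfrac b{r\lambda}\big)^\delta b^Q+AS\Big)\qquad\text{for }\lambda>0,\tag{1}$$
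$$a(B')^Q\le C\big((r'/r)^\delta b^Q+AS\big)\qquad\text{for balls }B'\subseteq B\text{ of radius }r',\tag{2}$$
$$F(B)\le C\big(S+L^{1-\delta}b^Q\big).\tag{3}$$

*Proof.* We may assume $b>0$ and use 4.1. Let $0\le\zeta\le1$ be $4/r$-Lipschitz, equal to $1$ on $B$ and to $0$ outside $\frac54B$. Put
$$\phi_j=\lambda_j^{Q-s}\int_{\{|\nabla u|>\lambda_j/2\}}\zeta|\nabla u|^s .$$
Then $\sum_j\phi_j\le C\mu(2B)<\infty$.

Let $j\ge j_0$, and let $B_i$ be the Whitney balls of $E_j$. On these balls, and on the balls $5B'$ of 2.2(2), the oscillation of $\zeta$ is at most $C\ell_j/r$. Hence 2.2(2) and 4.1(1) give
$$\lambda_j^Q\sum_i\Big(\sup_{B_i}\zeta+\frac{r_i}r\Big)|B_i|\le C\lambda_j^Q\int_{E_j}\Big(\zeta+\frac{\ell_j}r\Big)\le C(\phi_j+\epsilon_j).\tag{4}$$
By 2.2(1), the quantities $\lambda_j^{Q-s}\int_{E_j}\zeta|\nabla u|^s$ and $\lambda_j\int_{E_j}\zeta|\nabla u|^{Q-1}$ obey the same bound. If $B_i$ meets $\frac54B$, then 4.4(1) gives
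$$F(B_i)\le K\mu(2B_i)^{1+\kappa}+CL\lambda_j^Q|B_i|.\tag{5}$$
The first terms on the right have sum at most $CS$.

We test with $\zeta(u_{j+1}-u_j)$. By 4.1(1) and 4.1(2), the term containing $\nabla\zeta$ is at most $C\epsilon_j$. For the right-hand side we use 2.4(2), (4), (5), and $\lambda_jr_i\le CA$. This gives
$$\int\zeta\,\mathcal A(x,\nabla u)\bullet\nabla(u_{j+1}-u_j)\le C(\epsilon_j+AS+LA\phi_j).$$
Sum this inequality over the indices $j,\dots,k-1$. The gradient of $u_k-u_j$ vanishes outside $E_j$, equals $\nabla u-\nabla u_j$ on $E_j\setminus E_k$, and is at most $C\lambda_k$ on $E_k$. Therefore
$$\int_{E_j\setminus E_k}\zeta|\nabla u|^Q\le C\Big(\phi_j+\phi_k+\epsilon_j+(k-j)AS+LA\sum_{l=j}^k\phi_l\Big).$$
On the other hand,
$$\sum_{l=j}^k\phi_l\le C\int_{\{|\nabla u|>\lambda_j/2\}}\zeta|\nabla u|^s\min\{|\nabla u|,\lambda_k\}^{Q-s}.$$
We split this integral over $G\setminus E_j$, $E_j\setminus E_k$ and $E_k$. Absorbing the term with $LA$, we obtain
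$$\sum_{l=j}^k\phi_l\le C\big(\phi_j+\phi_k+\epsilon_j+(k-j)AS\big)\qquad\text{for }j_0\le j\le k.\tag{6}$$

Fix $l\ge j_0$, and let $T_n$ be the sum of the $\phi_i$ with $\max\{j_0,l-n\}\le i\le l+n$. Since $\phi_{j_0}\le Cb^Q$, (6) yields a constant $\theta<1$ such that, for $n\ge1$ and any $0<\delta\le1/4$,
$$T_{n-1}\le\theta T_n+C\big(2^{\delta(n-l)}b^Q+nAS\big).$$
Choose $\delta$ with $2^\delta\theta<1$. The sequence $T_n$ is bounded, so iteration gives
$$\phi_l\le C(2^{-\delta l}b^Q+AS).\tag{7}$$
This proves (1) for $\lambda\ge\lambda_{j_0}$. For smaller $\lambda$ the left side of (1) is at most $Cb^Q$.

For (3), choose $j\ge j_0$ with $L\le2^j\le CL$. Then $\int_{B\setminus E_j}|f|\le C\lambda_j^{Q-s}\int_B|\nabla u|^s\le CL^{1/2}b^Q$. By 2.4(2), (4) and (5), the contribution of $E_j$ to $F(B)$ is at most $CS+CL(\phi_j+\epsilon_j)$. Now (3) follows from (7).

Finally, (1) with $\lambda=y/r'$ gives
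$$a(B')^s\le y^s+Cy^{s-Q}\Big(\big(\tfrac{br'}{ry}\big)^\delta b^Q+AS\Big).$$
Take $y^Q=(r'/r)^{\delta'}b^Q+AS$ with $\delta'=\delta Q/(Q+\delta)$. This proves (2) with exponent $\delta'$. We replace $\delta$ by $\delta'$ in all three statements. ∎

## 5 Necks

**5.1.** In this section we prove the conservation law. The hypotheses of 4.4 remain in force. Fix a smooth non-increasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Given a point of $\Omega$, translate it to $0$, and let $t,J,\omega,c_0$ be associated with $\gamma(0)$ as in 2.3. Put
$$\Phi(\sigma)=\int\chi(t-\sigma)f\,dx\in\mathbb R^N .$$

The proof of 5.2 compares $\nabla u$ with the field $\xi(t)\otimes\nabla t$ that carries the same flux. The error terms that are linear in the difference of the two fields have mean zero on the level sets of $t$. The remaining terms are quadratic and are controlled by 2.3(c).

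**5.2 Lemma.** *There is a constant $n_0$ with the following property. Suppose $B_0\subseteq\Omega$ is a ball centred at $0$, $p+2\le q$, and $\{t<q+n_0\}\subseteq B_0$. Let*
$$b=\sup\{a(B):B\subseteq B_0\},\qquad S=K\mu\big(\{p-n_0<t<q+n_0\}\big)^{1+\kappa}.$$
*Then*
$$|\Phi(q)|\le|\Phi(p)|+C\big(S+L^{1-\delta}b^Q\big).$$

*Proof.* We may assume $0<b\le A$. Let $R=\{p<t<q\}$, $\lambda_0=C_0b$ and $\lambda=\Lambda\lambda_0$. The large constants $C_0$ and $\Lambda$ are fixed below, in this order. Until $\Lambda$ is fixed, no constant depends on it. The constant $c$ of 4.4 is chosen last, so that $\lambda$, $L\lambda$ and $\lambda^Q/b^{Q-1}$ are as small as we need. A *shell* is a set $\{\sigma<t<\sigma+C\}$. Its $\nu$ measure is bounded.

*Step 1: level sets.* Let $h=\|x\||\nabla u|1_{B_0}$ and $E_\lambda=\{\mathcal M(h^s)>\lambda^s\}$. We have $\int_{B(0,\rho)}h^s\le b^s\rho^Q$ for all $\rho$. Thus, if $C_0$ is large, $E_\lambda$ is a union of balls $B(y,\ell)$ with $\ell<\|y\|/100$, and $|E_\lambda\cap B(0,\rho)|\le C(b/\lambda)^s\rho^Q$. Increasing $C_0$, we get $\operatorname{dist}(x,G\setminus E_\lambda)\le\|x\|/100$ for all $x$. The same holds for $\lambda_0$.

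Put $\phi(\lambda)=\lambda^Q\nu(E_\lambda\cap R)$. Adding a shell to $R$ changes this by at most $C\lambda^Q$. By 2.2, for both levels,
$$\phi(\lambda)\le C\lambda^{Q-s}\!\int_{R\cap\{h>\lambda/2\}}\!h^s\,d\nu+C\lambda^Q,\qquad\lambda^{Q-s}\!\int_{R\cap E_\lambda}\!h^s\,d\nu\le C\big(\phi(\lambda)+\lambda^Q\big).\tag{1}$$

If $n_0$ is large, every Whitney ball $B_i$ of $E_\lambda$ meeting $\{p\le t\le q+1\}$ satisfies $2B_i\subseteq\{p-n_0<t<q+n_0\}$ and $a(2B_i)\le C\lambda r_i/\|x_i\|$. The same holds for $\lambda_0$. Apply 4.5(1), at the level $\lambda/(4\|x_i\|)$, to the Whitney balls of $E_{\lambda_0}$ meeting $R$. These balls cover almost all of $R\cap\{h>\lambda/2\}$. Summing and using (1), we obtain
$$\phi(\lambda)\le C\Lambda^{-\delta}\phi(\lambda_0)+C(AS+\lambda^Q).\tag{2}$$

From now on $E=E_\lambda$. Let $\Sigma$ be the sum of $F(B_i)$ over the Whitney balls of $E$ meeting $\{p\le t\le q+1\}$. By 4.5(3),
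$$\Sigma\le CS+CL^{1-\delta}\big(\phi(\lambda)+\lambda^Q\big).\tag{3}$$
We set
$$\Theta=\lambda\Sigma+\phi(\lambda)+\lambda^Q .$$

*Step 2: the comparison field.* For $p\le\sigma\le q$ define $m=m_1+m_2$ by
$$m_1(\sigma)=-\int_{\{t<\sigma\}\setminus E}f,\qquad m_2(\sigma)=-\int_E\chi(t-\sigma)f .$$
Outside $E$ we have $|f|\le C\lambda^Q\|x\|^{-Q}$. Hence $m$ is Lipschitz. Together with 2.4(2) this gives
$$|m+\Phi|\le C\lambda^Q,\qquad\int_p^q|m_2'|\le C\Sigma.\tag{4}$$
Define $\xi(\sigma)\in\mathbb R^N$ by $c_0|\xi|^{Q-2}\xi=m$. On $R$ put
$$W=\xi(t)\otimes\nabla t,\qquad D=\nabla u-W,\qquad Y=\mathcal A(x,\nabla u)-\mathcal A(0,W),$$
$$\mathcal E=(|W|+|D|)^{Q-2}|D|^2,\qquad e=\int_{R\setminus E}\mathcal E .$$
Note that $\mathcal A(0,W)=c_0^{-1}m(t)\otimes J$.

By the equation, $|\Phi|\le Cb^{Q-1}$. Hence $|\xi|+\|x\||W|\le C_1b$, with $C_1$ independent of $C_0$. We require $C_0\ge4C_1$. Then $|\nabla u|^Q\le C\mathcal E$ on $\{h>\lambda_0/2\}$, and (1) gives
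$$\phi(\lambda_0)\le C\big(e+\phi(\lambda)+\lambda^Q\big),\qquad\lambda\int_{R\cap E}\frac{|Y|}{\|x\|}\le C\Theta.\tag{5}$$

Let $\beta:\mathbb R\to\mathbb R^N$ be measurable and supported in $[p,q]$, with $|\beta|\le C\lambda$. Testing the equation with $-\int_t^\infty\beta$, we get
$$\int_RY\bullet(\beta(t)\otimes\nabla t)=\int_p^q\beta(\sigma)\bullet\Big(-\int_{\{t<\sigma\}}f-m(\sigma)\Big)d\sigma=\int_Ef\bullet\int_{t-1}^t\beta(\sigma)\chi(t-\sigma)\,d\sigma .$$
The last inner integral is a function of $t$ whose supremum and Lipschitz constant are at most $C\lambda$. By 2.4(2) and (5),
$$\Big|\int_{R\setminus E}Y\bullet(\beta(t)\otimes\nabla t)\Big|\le C\Theta.\tag{6}$$

*Step 3: the Poincaré inequality.* On a shell where $\|x\|$ is comparable to $\rho$, the restriction of $u$ to the complement of $E$ is $C\lambda/\rho$-Lipschitz. Extend these restrictions, and glue the extensions by a partition of unity in $t$. Neighbouring extensions differ by at most $C\lambda$, because every point is close to the complement of $E$. We obtain a map $v$ on $R$ with $v=u$ on $R\setminus E$, with $\|x\||\nabla v|\le C\lambda$, and with oscillation at most $C\lambda$ on each shell.

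Let $\bar v(t)$ be the conditional expectation of $v$ given $t$, with respect to the measure $\omega\,dx$. For a smooth scalar function $\psi$ supported in $(p,q)$, 2.3(b) gives $c_0\int\psi'\bar v=-\int\psi(t)\,\nabla v\,J$. Hence $|\bar v'|\le C\lambda$. The map $w=v-\bar v(t)$ therefore satisfies $|w|+\|x\||\nabla w|\le C\lambda$. We claim that
$$I:=\int_R|W|^Q\big(|w|+\|x\|^\alpha\big)^2\le C\lambda^2e+C\Theta.\tag{7}$$

The term with $\|x\|^\alpha$ contributes at most $Cb^Q$. For an integer $k$ let $Z_k=\{k<t<k+1\}$ and $Z_k^*=\{|t-k|<\Gamma\}$. The boundedly many $Z_k$ that meet $R$ and have $Z_k^*\not\subseteq R$ contribute at most $C\lambda^Q$. For the others, let $e_k=\int_{Z_k^*\setminus E}\mathcal E$, and let $\xi_k$ be the maximum of $|\xi|$ on $[k-\Gamma,k+\Gamma]$.

Suppose $|\xi|\ge\xi_k/2$ on this interval. We apply a dilate of 2.3(c) to $v-\int_k^t\xi$. Since the conditional expectation minimises the mean square distance to functions of $t$,
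$$\int_{Z_k}|W|^Q|w|^2\le C\xi_k^2\int_{Z_k^*}|W|^{Q-2}|\nabla v-W|^2\le C\lambda^2\big(e_k+\lambda^Q\nu(E\cap Z_k^*)\big).$$
Otherwise the variation of $m$ on the interval is at least $c\,\xi_k^{Q-1}$. Since $|f|\le C(|W|^Q+\mathcal E)$,
$$\xi_k^{Q-1}\le C\Big(\xi_k^Q+e_k+\int_{k-\Gamma}^{k+\Gamma}|m_2'|\Big).$$
The first term on the right is absorbed, and so
$$\int_{Z_k}|W|^Q|w|^2\le C\lambda^2\xi_k^Q\le C\lambda^3\Big(e_k+\int_{k-\Gamma}^{k+\Gamma}|m_2'|\Big).$$
Summing over $k$ and using (4) proves (7).

*Step 4: the energy estimate.* We have $\mathcal B(0,\bar v(t),W)=\omega\,\mathbf g(t)$, where $\mathbf g=|\xi|^{Q-2}\mathrm{II}_{\bar v}(\xi,\xi)$. By 2.5(b) and the usual inequalities for the $Q$-Laplacian, on $R\setminus E$ we have
$$|f-\omega\mathbf g(t)|\le C(|W|+|D|)^{Q-1}|D|+C|W|^Q\big(|w|+\|x\|^\alpha\big),\tag{8}$$
$$Y\bullet D\ge c\,\mathcal E-C\|x\|^{2\alpha}|W|^Q,\qquad|Y|\le C(|W|+|D|)^{Q-2}|D|+C\|x\|^\alpha|W|^{Q-1}.\tag{9}$$

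Let $\varphi=\zeta(t)w$, where $\zeta$ is a $1$-Lipschitz cut-off function supported in $[p,q]$ and equal to $1$ on $[p+1,q-1]$. The conditional expectation of $\varphi$ is zero. Hence $\int\omega\,\mathbf g(t)\bullet\varphi=0$. By 2.3(b), also
$$\int\mathcal A(0,W)\bullet\nabla\varphi=-c_0^{-1}\int\omega\,m'(t)\bullet\varphi=0 .$$
Therefore
$$\int Y\bullet\nabla\varphi=\int(f-\omega\mathbf g(t))\bullet\varphi .$$

On both sides the integral over $E$ is at most $C\Theta$ in absolute value, by (5) and 2.4(2). The two shells where $\zeta\ne1$ contribute at most $C\lambda^Q$ outside $E$. On $R\setminus E$ we have $\nabla w=D+(\xi-\bar v')(t)\otimes\nabla t$, and the second term is handled by (6). By (9), the left side is thus at least $ce-C\Theta$.

By (8) and Young's inequality, the right side is at most $(c/2+C\lambda)e+C(I+\Theta)$. Since $\lambda$ is small, (7) gives
$$e+I\le C\Theta .$$
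By (3) and $L\lambda\le1$, we have $\Theta\le C(\lambda S+\phi(\lambda)+\lambda^Q)$. Inserting this and (5) into (2), we get
$$\phi(\lambda)\le C\Lambda^{-\delta}\phi(\lambda)+C\big((A+\lambda)S+\lambda^Q\big).$$
We now fix $\Lambda$ so that the first term on the right is absorbed. It follows that
$$e+I+\Theta\le C(AS+b^Q),\qquad\Sigma\le C(S+L^{1-\delta}b^Q).\tag{10}$$

*Step 5: the modulus of the flux.* Let $\hat m=m/|m|$ and $\beta=|\xi|^{1-Q}\mathbf g$, both defined as zero where $m=0$. Then $|\beta|\le C|\xi|\le C\lambda$. By (4),
$$|m(q)|-|m(p)|=\int_p^q\hat m\bullet m'\le-\int_{R\setminus E}\hat m(t)\bullet f+C\Sigma.\tag{11}$$
We claim that, on $R\setminus E$,
$$\big|\hat m(t)\bullet f+\beta(t)\bullet Y\nabla t\big|\le C\mathcal E+C|W|^Q\big(|w|+\|x\|^\alpha\big)^2.\tag{12}$$

Where $|D|\ge|W|$, both terms on the left are at most $C|D|^Q\le C\mathcal E$. Where $|D|<|W|$, we use 2.5(a). It shows that $f$ is orthogonal to $\mathcal A(x,\nabla u)\nabla t$, so that $f\bullet Y\nabla t=-|\xi|^{Q-1}\omega\,\hat m\bullet f$. By (8) and (9), the left side of (12) then equals
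$$\frac{|(f-\omega\mathbf g)\bullet Y\nabla t|}{|\xi|^{Q-1}\omega}\le C|W|^Q\Big(\frac{|D|}{|W|}+|w|+\|x\|^\alpha\Big)\Big(\frac{|D|}{|W|}+\|x\|^\alpha\Big).$$
This proves (12).

By (6), (11) and (12), $|m(q)|-|m(p)|\le C(e+I+\Theta+\Sigma)$. The conclusion follows from (4) and (10). ∎

## 6 Concentration and continuity

In this section we show that the constant $K$ of 4.4 can be taken to be zero, and we deduce continuity. The first lemma says that, in a limit, only the atoms of the energy carry flux.

**6.1 Lemma.** *Let $u_j$ be admissible solutions on $B(0,2)$ of type $(K_j,L_j,A_j)$, with $L_j\to\infty$ and $L_jA_j\to0$. Suppose*
$$\mu_j(B(0,2))\le M_j,\qquad S_j:=K_jM_j^{1+\kappa}>0,\qquad\sup_j\frac{L_j\,a_j(B(0,2))^Q}{S_j}<\infty,$$
*and suppose that $\mu_j/M_j$ converges weakly in $B(0,2)$ to $\bar\mu$. Let $\eta_j$ be uniformly Lipschitz maps that vanish outside $B(0,3/2)$ and converge uniformly to $\eta$. Then*
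$$\limsup_jS_j^{-1}\int f_j\bullet\eta_j\le\sum_x|\eta(x)|\,\bar\mu(\{x\})^{1+\kappa}.$$

*Proof.* Constants in this proof may depend on the sequences. Let $\|x\|\le7/4$ and let $\rho$ be small. By 4.5(2), $L_ja_j(B(x,2\rho))^Q\le C(\rho^\delta+L_jA_j)S_j$. Hence 4.4(1) and 4.5(3) give, respectively,
$$\limsup_jF_j(B(x,\rho))/S_j\le\bar\mu(\bar B(x,2\rho))^{1+\kappa}+C\rho^\delta,\tag{1}$$
$$\limsup_jF_j(B(x,\rho))/S_j\le C\bar\mu(\bar B(x,2\rho))^{1+\kappa}.\tag{2}$$

Fix $\epsilon>0$. Let $x_1,\dots,x_k$ be the atoms of $\bar\mu$ in $\bar B(0,3/2)$ with mass at least $\epsilon$. Take $\rho$ so small that the balls $\bar B(x_i,2\rho)$ are disjoint and contain no other atoms of such mass. Write
$$\eta_j=\sum_i\eta_j(x_i)\,\big(1-d(x_i,\cdot)/\rho\big)_++\tilde\eta_j .$$
By (1), the contribution of the sum is at most $\sum_i|\eta(x_i)|\big(\bar\mu(\bar B(x_i,2\rho))^{1+\kappa}+C\rho^\delta\big)$.

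The maps $\tilde\eta_j$ are bounded, $C/\rho$-Lipschitz, and vanish at each $x_i$. Decompose them by a partition of unity on balls of radius $\rho'\ll\rho$ with bounded overlap, and apply (2). The balls whose closed doubles contain some $x_i$ contribute at most $C\rho'/\rho$ in total. If $\rho'$ is small, the other closed doubles have $\bar\mu$ measure at most $\epsilon$, so these balls contribute at most $C\epsilon^\kappa$. We let $\rho'$, $\rho$ and $\epsilon$ tend to zero, in this order. ∎

**6.2 Theorem.** *There are $\varepsilon_0>0$, $\delta>0$ and $C$, depending only on $G,N,\alpha,\Gamma$, with the following property. Suppose $u$ is admissible, $\mu(\Omega)\le\varepsilon_0$, and $B$ is a ball of radius $r$ with $2B\subseteq\Omega$. Then $\nabla u\in L^{Q+\delta/2}(B)$, and $u$ has a representative with*
$$|u(x)-u(y)|\le C\big(d(x,y)/r\big)^{\delta/Q}\mu(2B)^{1/Q}\qquad\text{for }x,y\in\tfrac12B .$$

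*Proof.* It suffices to find $L$ and $A$ such that every admissible solution with $\mu(\Omega)\le A^Q$ has type $(0,L,A)$. Indeed, after decreasing $A$ we may then apply 4.5 with $S=0$. Inequality 4.5(1) gives the higher integrability. Inequality 4.5(2) and the Poincaré inequality give the Hölder estimate, by Campanato's argument.

Suppose there are no such $L$ and $A$. Put $L_j=j$ and $A_j=j^{-2}$. Then there are admissible solutions $u_j$ with energy at most $A_j^Q$ such that
$$K_j=\sup\Big\{\frac{F_j(B)}{\mu_j(2B)^{1+\kappa}}:\ 2B\subseteq\Omega_j,\ F_j(B)>L_j\,a_j(2B)^Q\Big\}>0 .$$
By 2.5(c), $K_j\le2\Gamma$ for $j\ge2\Gamma$. By construction $u_j$ has type $(K_j,L_j,A_j)$.

Choose an almost extremal ball, rescale it to $B(0,1)$, and restrict $u_j$ to $B(0,2)$. With $M_j=\mu_j(B(0,2))$ and $S_j=K_jM_j^{1+\kappa}$ we have
$$F_j(B(0,1))/S_j\to1,\qquad L_j\,a_j(B(0,2))^Q\le S_j .$$
We pass to subsequences without further mention. Let $\eta_j$ compete in the definition of $F_j(B(0,1))$, with $S_j^{-1}\int f_j\bullet\eta_j\to1$. By 6.1, $1\le\sum_x|\eta(x)|\bar\mu(\{x\})^{1+\kappa}$, where $|\eta|\le1$ and $\bar\mu$ has mass at most $1$. Hence $\bar\mu$ is the unit mass at some point $x_*\in B(0,1)$.

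Fix $0<\epsilon<1/2$. Among the closed balls with centre in $\bar B(x_*,1/16)$ and $\mu_j$ measure at least $(1-\epsilon)M_j$, let $\bar B(y_j,\rho_j)$ have the least radius. Then $0<\rho_j\to0$ and $y_j\to x_*$.

We apply 5.2 at $y_j$, denoting the corresponding functions by $t_j$ and $\Phi_j$. We take
$$B_0=B(y_j,1/4),\qquad q=-\log4-\Gamma-n_0,\qquad p_j=\log\rho_j+\Gamma+n_0 .$$
The set $\{p_j-n_0<t_j<q+n_0\}$ lies in $B_0\setminus\bar B(y_j,\rho_j)$, so its $\mu_j$ measure is at most $\epsilon M_j$. By 4.5(2), the numbers $b_j$ of 5.2 satisfy $L_jb_j^Q\le CS_j$. Therefore
$$|\Phi_j(q)|\le|\Phi_j(p_j)|+C\big(\epsilon^{1+\kappa}+L_j^{-\delta}\big)S_j,\tag{1}$$
with $C$ independent of $\epsilon$.

The maps $\eta_j-\eta_j(x_*)\chi(t_j-q)$ are uniformly Lipschitz and vanish at $x_*$ for large $j$. Applying 6.1 to them gives
$$\liminf_j|\Phi_j(q)|/S_j\ge1.\tag{2}$$

Next let $r_j=e^{p_j+1+\Gamma}$, which is a fixed multiple of $\rho_j$, and rescale $B(y_j,r_j)$ to $B(0,1)$. The hypotheses of 6.1 hold again with the same $M_j$, since $L_jb_j^Q\le CS_j$. The rescaled functions $\chi(t_j-p_j)$ are uniformly Lipschitz and vanish outside $B(0,1)$.

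The new limit measure has no atom of mass greater than $1-\epsilon$. Otherwise, for large $j$, a ball of radius $\rho_j/2$ would have competed in the choice of $\rho_j$. We apply 6.1 to $\chi(t_j-p_j)$, multiplied by a unit vector in the direction of $\Phi_j(p_j)$, and obtain
$$\limsup_j|\Phi_j(p_j)|/S_j\le(1-\epsilon)^\kappa\le1-\kappa\epsilon.\tag{3}$$

Together, (1), (2) and (3) give $\kappa\epsilon\le C\epsilon^{1+\kappa}$. This is false for small $\epsilon$. ∎

**6.3 Corollary.** *The following maps are locally Hölder continuous, and their gradients are locally integrable to a power greater than the homogeneous dimension of the domain.*

(a) *Weakly $Q$-harmonic maps from a contact sub-Riemannian manifold, with a Hölder continuous metric, into a smooth closed Riemannian manifold.*

(b) *Weakly $Q$-harmonic maps from an open subset of a group of Heisenberg type, with its standard metric, into a smooth closed Riemannian manifold.*

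(c) *For $n\ge3$, weakly $n$-harmonic maps from a Riemannian $n$-manifold into a smooth closed Riemannian manifold, and $W^{1,n}$ solutions on open subsets of $\mathbb R^n$ of $-\operatorname{div}(|Du|^{n-2}Du)=H(u)\mathbf Ju$ with bounded Borel $H$.*

*Proof.* Embed the target isometrically. In case (a), Darboux's theorem identifies a neighbourhood of a given point, together with its contact distribution, with an open subset of $\mathbb H^n$. The energy becomes $\int|\nabla u|_x^Q\,dx$, where the density of the volume has been absorbed into the Hölder continuous matrix $\gamma$.

In all cases, 3.2 shows that the matrices $\gamma(x)$ are locally tame with a uniform constant. On a small ball the energy is small. There $u$ is admissible by 4.2 or 4.3, and 6.2 applies. ∎

**6.4 Remark.** Theorem 6.2 and Lemma 4.2 hold on every Carnot group; the particular group enters only through 2.3. Thus the theorem of the introduction extends to each Carnot group whose Green function has a bounded horizontal gradient on annuli and satisfies 2.3(c). We have not proved this for all Carnot groups, so the case of general Hörmander systems remains open for general targets. We also make no claim about continuity of the horizontal gradient.
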